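\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Zbar}{\overline{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\hk}{\hat\kappa}
\newcommand{\hp}{\hat\psi}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Factorial growth for subvarieties of the moduli of curves]
{Factorial growth of the degree and the Euler characteristic
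of subvarieties of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sufficiently large subvariety of the moduli space of
curves inherits the factorial growth found by Harer and Zagier. If
$Z\subset\cM_g$ has codimension $j\le g-2$, then its Weil--Petersson volume and
the absolute value of its intersection cohomology Euler characteristic are at
least $c^g g^{2(g-j)}$, with $c>0$ absolute. Super-exponential growth is
therefore forced in dimension $(2+\varepsilon)g$, and the constant $2$ is
optimal. The reason is that on every subvariety the top power of a $\psi$-class
is factorially smaller than the volume, while its denominator cannot be too
large.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sect:intro}

Harer and Zagier \cite{HZ} computed the orbifold Euler characteristic of the
moduli stack $\cM_g$ of smooth complex curves of genus $g\ge2$:
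\begin{equation}
\label{eq:HZ}
\chi(\cM_g)=\frac{\zeta(1-2g)}{2-2g},
\qquad
|\chi(\cM_g)|=g^{2g}e^{O(g)}.
\end{equation}
The Weil--Petersson volume of $\cM_g$ is also of size $g^{2g}e^{O(g)}$
\cite{Gr,ST,MZ}. Formula \eqref{eq:HZ} comes from the decomposition of the
pointed moduli space into cells indexed by ribbon graphs, which Kontsevich
\cite{K} later used to determine the intersection numbers of the
$\psi$-classes. Mulase and Penkava \cite{MP} assembled the cells into one
Laurent polynomial, determined by a topological recursion. It has the Euler
characteristic as a special value and the $\psi$-class intersection numbers in
its leading coefficients.

These computations concern the whole moduli space. An algebraic subvariety is
usually not a union of cells and obeys no recursion. It can also be very
simple: the hyperelliptic locus has dimension $2g-1$, and its Euler
characteristic tends to $0$ as $g$ grows. This raises a question.
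\emph{How large can a subvariety of $\cM_g$ be and still escape factorial
growth?} We show that its dimension is at most $2g+o(g)$. The proof compares the
Euler characteristic with the $\psi$-class intersection numbers by inequalities
that hold on every subvariety.

A \emph{subvariety} $Z\subset\cM_{g,n}$ is a closed integral substack. Its
closure in $\Mbar_{g,n}$ is $\Zbar$, and $\kappa_1$ is the ample class of
\cite{AC}. Given a finite \'etale cover $U\to\cM_g$ of degree $N$ by a variety,
let $Z_U$ be the preimage of $Z\subset\cM_g$ and put
$$
I\chi(Z)=\frac1N\sum_i(-1)^i\dim IH^i(Z_U;\bQ).
$$
This number is independent of $U$, and is the orbifold Euler characteristic if
$Z$ is smooth. Similarly, $\chi(P)=\chi(U,P|_U)/N$ for a perverse sheaf $P$ on
$\cM_g$. The letters $c$ and $C$ denote positive \emph{absolute} constants,
whose values may change from line to line.

\begin{thm}
\label{thm:main}
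Let $g\ge2$, and let $Z\subset\cM_g$ be a subvariety of codimension
$j\le g-2$ and dimension $k=3g-3-j$. Then
\begin{equation}
\label{eq:main}
\frac1{k!}\int_{\Zbar}\kappa_1^k\;\ge\;c^g\,g^{2(g-j)}
\qquad\text{and}\qquad
(-1)^k I\chi(Z)\;\ge\;c^g\,g^{2(g-j)}.
\end{equation}
The same lower bound holds for $\chi(P)$, for every perverse sheaf $P$ whose
support has $Z$ as an irreducible component.
\end{thm}

The lower bound is $|\chi(\cM_{g-j})|\,e^{O(g)}$. Thus, up to an exponential
factor, imposing $j$ algebraic conditions on a curve simplifies the moduli
space no more than lowering the genus by $j$ does. If $k\ge(2+\varepsilon)g$,
then both quantities in \eqref{eq:main} are at least $c^g g^{2\varepsilon g}$.
The hyperelliptic locus shows that the constant $2$ cannot be lowered.

\begin{rem}
\begin{enumerate}
\item
The inequality $\chi(P)\ge0$ on $\cM_g$ is due to Arapura and Patel
\cite{AP}. Strict inequality for sheaves of full support is studied in
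\cite{AMP}, and ball quotients are treated in \cite{AM}. Our passage from the
first inequality of \eqref{eq:main} to the second is a quantitative form of the
positivity argument used in these papers. The main content of
Theorem~\ref{thm:main} is the first inequality.
\item
Lower bounds for volumes of subvarieties are usually obtained from the
injectivity radius, as in the work of Hwang and To \cite{HT}. Such an argument
would require knowing which curves occur in $Z$. Here nothing is assumed about
$Z$ except its dimension.
\item
The exponent $2(g-j)$ is optimal at both ends, $j=0$ and $j=g-2$. We do not
know whether it is optimal in between, and we obtain no information on
individual Betti numbers.
\end{enumerate}
\end{rem}

The bound on the volume results from two estimates that point in opposite
directions.

\begin{thm}
\label{thm:psi}
Let $Z\subset\cM_{g,n}$ be a subvariety of dimension $k$.
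\begin{enumerate}
\item
For all non-negative integers $d_1,\dots,d_n$ with sum $k$,
\begin{equation}
\label{eq:upper}
0<\int_{\Zbar}\psi_1^{d_1}\cdots\psi_n^{d_n}
\le\frac{C^k}{d_1!\cdots d_n!}\cdot\frac1{k!}\int_{\Zbar}\kappa_1^k .
\end{equation}
\item
If $n=1$ and $k\ge2g$, then the rational number $\int_{\Zbar}\psi_1^k$ has
denominator at most $C^g g^{4g-2-k}$.
\end{enumerate}
\end{thm}

For $Z=\cM_{g,n}$, part (1) follows from estimates that Mirzakhani \cite{Mir}
derived from her recursion. We prove it by a pointwise comparison of two
K\"ahler forms, which can be restricted to any subvariety. Denominators of
tautological integrals over all of $\Mbar_{g,n}$ have been studied by Liu and
Xu \cite{LX} and by Holmes \cite{Ho}. Part (2) combines two known ideas. One is
Minkowski's method of varying the level of a cover, which Ekedahl and van der
Geer \cite{EG} applied to the Hodge bundle. The other is that high powers of
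$\psi$ are supported deep in the boundary \cite{Mum,GV,LP}.

Theorem~\ref{thm:main} also bears on the classical problem of writing down
curves with many free parameters. The standard families of hyperelliptic and
trigonal curves have $2g+O(1)$ moduli, and $\kappa_1$ has degree $O(g)$ on
their pencils. No family with pencils of such small degree does much better.

\begin{cor}
\label{cor:rational}
Let $f:\bP^k\dashrightarrow\cM_g$ be a generically finite rational map with
$k\ge2g-1$, and let $e$ be the degree of $\kappa_1$ on a general line. Then
$e\ge c\,g^{3-4g/k}$. In particular, $e=O(g)$ implies
$k\le 2g+O(g/\log g)$.
\end{cor}

Section~\ref{sect:metrics} collects the facts about metrics that we use. The
two parts of Theorem~\ref{thm:psi} are proved in Sections~\ref{sect:TZ} and
\ref{sect:denominator}. In Section~\ref{sect:euler} we bound the Euler
characteristic from below by the volume. Theorem~\ref{thm:main} and its
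corollary are deduced in Section~\ref{sect:consequences}, and the appendix
tests the estimates on examples.

\section{Metrics on the moduli space}
\label{sect:metrics}

A point of $\cM_{g,n}$ is a hyperbolic surface $S=\Gamma\backslash\bH$ with $n$
cusps. The tangent space there consists of the harmonic Beltrami differentials
$\mu=y^2\bar\phi$, where $z=x+iy$ and $\phi$ is a cusp form of weight $4$ for
$\Gamma$. The Weil--Petersson norm is $\|\mu\|^2=\int_S|\mu|^2dA$, where
$dA=dx\,dy/y^2$. Put the $i$-th cusp at $\infty$, with stabilizer generated by
$z\mapsto z+1$. In unfolded form, the Takhtajan--Zograf norm \cite{TZ} is
\begin{equation}
\label{eq:TZ}
\|\mu\|_i^2=\int_0^\infty\!\!\int_0^1|\mu|^2\,dx\,dy .
\end{equation}
Let $\omega$ and $\omega_i$ be the K\"ahler forms of these positive definite
metrics, with the convention that $|dz|^2$ corresponds to
$\frac{\sqrt{-1}}2dz\wedge d\bar z$. We set
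$$
\hk=\frac{\omega}{\pi^2},\qquad \hp_i=\frac43\,\omega_i .
$$
Three facts about the boundary will be needed.

\smallskip
\noindent(a) \emph{The form $\hk$ is the Chern form of a metric on the line
bundle $\kappa_1$ that is continuous on $\Mbar_{g,n}$.}
For $n=0$ this is due to Wolpert \cite{W85,W90}. For $n>0$, restrict his metric
along the map $\Mbar_{g,n}\to\Mbar_{g+n}$ that attaches fixed elliptic tails.
The curvature of the restriction is the weak limit of the curvatures on nearby
slices with constant plumbing parameters. This limit is $\hk$ by Masur's
theorem \cite{Ma}.

\smallskip
\noindent(b) \emph{The form $\hp_i$ is the Chern form of a metric on the
cotangent line bundle $\bL_i$ that is bounded above and below by smooth metrics
on $\Mbar_{g,n}$.}
The metric is defined by $\|dw\|=1$, where $w=e^{2\pi\sqrt{-1}z}$, and its
curvature is computed in \cite{W07}. To check the bounds, take a local family
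of stable curves and a fiber coordinate $\xi$, $|\xi|<1$, centered at the $i$-th
section. The punctured $\xi$-disc lifts to the cover $0<|w|<1$ of $S$. So $w$ is
a univalent function of $\xi$, and $|w'(0)|\le1$ by the Schwarz lemma. If
$|w'(0)|$ tended to $0$, then Koebe's distortion theorem would force the
hyperbolic length of the circle $|\xi|=1/2$ to tend to $0$. This is impossible,
because the hyperbolic metric of the fibers is continuous away from the nodes
and the punctures \cite{Bers,W90}.

\smallskip
\noindent(c) \emph{On the logarithmic cotangent bundle of $\Mbar_g$, the
Weil--Petersson cometric differs from a smooth metric by a factor at most a
power of $\sum_e\log(1/|t_e|)$}, where the $t_e$ are local equations of the
boundary \cite{Ma}.

\smallskip
Singularities as mild as these do not affect intersection numbers. This is
standard in pluripotential theory, and we include a proof.

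\begin{lem}
\label{lem:mass}
Let $Y$ be a smooth projective variety of dimension $d$, and $D=\{s=0\}$ an
effective divisor, with a smooth norm $|s|$. Let $L_1,\dots,L_d$ be line bundles
on $Y$ with smooth metrics $h_1,\dots,h_d$ over $Y\setminus D$ of semipositive
curvature. Suppose that $\log(h_a/h_a^0)=o(\log|s|)$ as $|s|\to0$, where
$h_a^0$ is smooth on $Y$. Then
$$
\int_{Y\setminus D}c_1(L_1,h_1)\wedge\cdots\wedge c_1(L_d,h_d)=L_1\cdots L_d .
$$
\end{lem}

\begin{proof}
By polarization it suffices to treat a single pair $(L,h)$. Write
$c_1(L,h)=\theta+dd^c\varphi$ with $\theta$ smooth on $Y$ and
$\varphi=o(\log|s|)$. Off $D$ we have $dd^c\log|s|^2=-\eta$ with $\eta$ smooth
on $Y$. Choose a K\"ahler form $\alpha$ such that $\beta=\theta+\alpha$ is
K\"ahler.

Suppose that $u,v$ are smooth on $Y\setminus D$, that $\beta+dd^cu$ and
$\beta+dd^cv$ are semipositive, and that $u-v\to-\infty$ along $D$. A
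regularized maximum of $u$ and $v-R$ equals $v-R$ near $D$, and equals $u$ on
any given compact set if $R$ is large. Stokes' theorem therefore gives
$\int(\beta+dd^cu)^d\le\int(\beta+dd^cv)^d$.

Apply this to the three functions $2\epsilon\log|s|^2$,
$\varphi+\epsilon\log|s|^2$ and $0$. For small $\epsilon>0$ we obtain
$$
\int_Y(\beta-2\epsilon\eta)^d
\le\int_{Y\setminus D}\big(c_1(L,h)+\alpha-\epsilon\eta\big)^d
\le\int_Y\beta^d .
$$
Letting $\epsilon\to0$ gives $\int(c_1(L,h)+\alpha)^d=(L+[\alpha])^d$. The same
holds with $\alpha$ replaced by $t\alpha$ for every $t\ge1$. Both sides are
polynomials in $t$, and we compare their constant terms.
\end{proof}

We apply the lemma to a smooth projective variety that is generically finite
over $\Zbar$. By (a) and (b), every intersection number of
$\kappa_1,\psi_1,\dots,\psi_n$ on $\Zbar$ is the integral of the corresponding
product of $\hk,\hp_1,\dots,\hp_n$ over the smooth locus of $Z$.

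\section{Comparison of the two K\"ahler forms}
\label{sect:TZ}

In this section we prove Theorem~\ref{thm:psi}(1). Fix a hyperbolic surface
$S=\Gamma\backslash\bH$ of finite area with a cusp at $\infty$, normalized as
above. Let $T$ be the positive operator on harmonic Beltrami differentials that
represents the form \eqref{eq:TZ} with respect to the Weil--Petersson product.

\begin{thm}
\label{thm:det}
For every such surface and every $t\ge1$,
\begin{equation}
\label{eq:det}
\log\det(1+tT)\le C\sqrt t .
\end{equation}
\end{thm}

We will cut the strip in \eqref{eq:TZ} into pieces of bounded hyperbolic size.
A piece in the thin part may cover its image in $S$ many times, so we first show
that such pieces are rare. For
$\gamma=\left(\begin{smallmatrix}\gamma_{11}&\gamma_{12}\\
\gamma_{21}&\gamma_{22}\end{smallmatrix}\right)\in\Gamma\setminus\{1\}$, put
$$
\delta_\gamma(z)=2\sinh\frac{d(z,\gamma z)}2
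=\frac{|\gamma_{21}z^2+(\gamma_{22}-\gamma_{11})z-\gamma_{12}|}{y}.
$$
Let $\delta=\min_\gamma\delta_\gamma$ and $M=\max(1,1/\delta)$. The numerator
has no zero in $\bH$. After conjugation, $\delta_\gamma$ is a multiple of $1/y$
if $\gamma$ is parabolic. If $\gamma$ is hyperbolic of translation length $l$,
then $\delta_\gamma=2\sinh(l/2)\cosh\rho$, where $\rho$ is the distance to the
axis. With $\Delta=y^2(\partial_x^2+\partial_y^2)$, it follows that
\begin{equation}
\label{eq:delta}
\Delta\log\delta_\gamma=1,\qquad
|\nabla\log\delta_\gamma|\le1,\qquad
\delta_{\gamma^m}\ge|m|\,\delta_\gamma .
\end{equation}
In particular $\log M$ is $1$-Lipschitz.

\begin{lem}
\label{lem:thin}
The projection of the hyperbolic ball $B(z,2)$ to $S$ is at most $CM(z)$ to
one. Moreover,
\begin{equation}
\label{eq:thin}
\int_0^1M(x+iy)^{3/4}\,dx\le C\qquad\text{for }0<y\le2 .
\end{equation}
\end{lem}

\begin{proof}
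By the Margulis lemma there is an absolute $\epsilon\in(0,1/2)$ such that, for
each $z$, the elements with $\delta_\gamma(z)<2\epsilon$ are powers of one
primitive element. By \eqref{eq:delta} there are at most $CM(z)$ of them. Cover
$B(z,4)$ by boundedly many balls of diameter less than $\epsilon$. Each contains
at most $CM(z)$ points of the orbit of $z$, and the first assertion follows.

For the second we use a Margulis function, in the manner of \cite{EMM}. Let
$f\ge0$ be a fixed smooth function with $f(s)=s^{-3/4}$ for $s\le\epsilon$ and
$f(s)=0$ for $s\ge3\epsilon/2$. On the set $\delta<2\epsilon$, the function
$\delta$ locally equals a single $\delta_\gamma$. Thus $u=f(\delta)$ is smooth.
By \eqref{eq:delta},
$$
\Delta\,\delta_\gamma^{-3/4}
=\Big(\frac9{16}|\nabla\log\delta_\gamma|^2-\frac34\Big)\delta_\gamma^{-3/4}
\le-\frac3{16}\,\delta_\gamma^{-3/4},
$$
and $\Delta u$ is bounded where $\delta\ge\epsilon$. Hence
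$\Delta u+\frac3{16}u\le C$ everywhere. The average
$\bar u(y)=\int_0^1u(x+iy)\,dx$ therefore satisfies
$$
b(y):=y^2\bar u''(y)+\tfrac3{16}\bar u(y)\le C .
$$
For $y\ge1/\epsilon$ we have $\delta=1/y$, so $\bar u=y^{3/4}$ and $b=0$.
Variation of parameters gives, for $y\le1/\epsilon$,
$$
\bar u(y)=y^{3/4}
+2\int_y^{1/\epsilon}\Big[\Big(\frac yv\Big)^{1/4}-\Big(\frac yv\Big)^{3/4}\Big]
b(v)\,\frac{dv}v .
$$
The expression in brackets is non-negative, and its integral against $dv/v$ is
at most $4$. So $\bar u\le C$ in this range. Since $M^{3/4}\le u+C$, we obtain
\eqref{eq:thin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Divide the strip $0\le x\le1$ into the region $y\ge2$ and the squares
$$
Q=[a2^{-m},(a+1)2^{-m}]\times[2^{-m},2^{1-m}],
\qquad m\ge0,\quad0\le a<2^m .
$$
We call $m$ the level of $Q$. Correspondingly $T=T_\infty+\sum_QT_Q$, a sum of
semipositive operators. Let $\lambda_0\ge\lambda_1\ge\cdots$ denote eigenvalues.

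The square $Q$ lies in $B(z_Q,1)$, where $z_Q$ is its center. In the disc model
centered at $z_Q$, the Taylor monomials of $\phi$ are orthogonal on every
concentric ball. The balls of radii $1$ and $2$ have Euclidean radii
$\tanh\frac12$ and $\tanh1$, whose squared ratio is less than $1/2$. So if
$\phi$ vanishes to order $i$ at $z_Q$, then
$$
\int_{B(z_Q,1)}|\mu|^2dA\le C2^{-i}\int_{B(z_Q,2)}|\mu|^2dA
\le C2^{-i}M(z_Q)\,\|\mu\|^2 .
$$
Vanishing to order $i$ imposes at most $i$ linear conditions, and
$dx\,dy\le4^{1-m}dA$ on $Q$. The minimax principle gives
\begin{equation}
\label{eq:eigen}
\lambda_i(T_Q)\le C\,2^{-i}\,4^{-m}M(z_Q).
\end{equation}
For $T_\infty$ we use the Fourier expansion of $\phi$ instead. The region $y>1$
of the strip embeds in $S$ by Shimizu's lemma, and
$$
\int_2^\infty y^4e^{-4\pi ly}\,dy\le C2^{-l}\int_1^\infty y^2e^{-4\pi ly}\,dy
\qquad(l\ge1).
$$
Hence $\lambda_i(T_\infty)\le C2^{-i}$.

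For $0<p\le1$ we have $\log(1+s)\le s^p/p$. We use this with $p=1/4$ and
$p=3/4$. By \eqref{eq:thin} and the Lipschitz property of $\log M$, the sum of
$M(z_Q)^p$ over the squares of level $m$ is at most $C2^m$ for both values of
$p$. Thus \eqref{eq:eigen} yields
$$
\sum_{Q\text{ of level }m}\log\det(1+tT_Q)
\le C\,2^m\min\big((t4^{-m})^{1/4},(t4^{-m})^{3/4}\big).
$$
Semipositive operators satisfy $\det(1+A+B)\le\det(1+A)\det(1+B)$. Therefore
$$
\log\det(1+tT)\le Ct^{1/4}
+C\sum_{2^m\le\sqrt t}t^{1/4}2^{m/2}
+C\sum_{2^m>\sqrt t}t^{3/4}2^{-m/2}\le C\sqrt t .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:psi}(1)]
Let $T_i$ be the operator attached to the $i$-th cusp. On a tangent space of
$Z$, the ratio of $(\hk+\sum_id_i^2\hp_i)^k$ to $\hk^k$ is the determinant of the
compression of $1+\frac{4\pi^2}3\sum_id_i^2T_i$. This is at most the determinant
on the whole tangent space, which is at most
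$$
\prod_{d_i>0}\det\Big(1+\frac{4\pi^2}3d_i^2T_i\Big)\le C^k
$$
by Theorem~\ref{thm:det}. All terms in the multinomial expansion of
$(\hk+\sum_id_i^2\hp_i)^k$ are non-negative. Keeping just one of them, we find
$$
k!\,\prod_i\frac{d_i^{2d_i}}{d_i!}\;
\hp_1^{d_1}\wedge\cdots\wedge\hp_n^{d_n}\le C^k\hk^k .
$$
Now use $d^{2d}\ge(d!)^2$ and integrate over $Z$. The integral on the left is
positive, because each $\hp_i$ is positive definite.
\end{proof}

\section{Denominators of the intersection numbers}
\label{sect:denominator}

In this section we prove Theorem~\ref{thm:psi}(2). We write $\bL=\bL_1$ and
$\psi=\psi_1$, and let $\bE$ be the Hodge bundle on $\Mbar_{g,1}$.

A one-pointed stable curve is a \emph{star of type} $(h_1,\dots,h_r)$ if the
marked point lies on a smooth rational component, and the rest of the curve has
$r$ connected components, each attached to it at a single node and of
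arithmetic genera $h_1,\dots,h_r$. Stability gives $r\ge2$ and $h_a\ge1$, and we
have $\sum_ah_a=g$.

\begin{lem}
\label{lem:star}
The evaluation map $\bE\to\bL$ is surjective away from the stars.
\end{lem}

\begin{proof}
Suppose that all sections of the dualizing sheaf vanish at the marked point $x$.
By Riemann--Roch, the curve has a function whose only pole is a simple pole at
$x$. It maps the component containing $x$ isomorphically onto $\bP^1$, and is
constant on each connected component of the rest. Each of the latter therefore
meets the marked component only once.
\end{proof}

We next describe a cover of the locus of stars. For a prime $\ell\ge3$ and
$h\ge2$, the normalization of $\Mbar_h$ in the space of symplectic level $\ell$
structures is a projective scheme \cite{D}. It has quotient singularities, so it
is flat over the smooth stack $\Mbar_h$. Let $X_h$ be its pullback to
$\Mbar_{h,1}$, and let $X_1$ be the modular curve of level $\ell$. Then $X_h$
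is a projective scheme, and $X_h\to\Mbar_{h,1}$ is finite and flat of degree
$|\Sp_{2h}(\bF_\ell)|$.

The reduced locally closed substack $\mathcal S$ of stars of type
$(h_1,\dots,h_r)$ is the quotient of $\cM_{0,r+1}\times\prod_a\Mbar_{h_a,1}$ by
the permutations of the tails that preserve their genera. Hence the gluing map
\begin{equation}
\label{eq:glue}
P=\Mbar_{0,r+1}\times X_{h_1}\times\cdots\times X_{h_r}
\longrightarrow\Mbar_{g,1}
\end{equation}
restricts to a finite flat cover of $\mathcal S$, whose degree divides
\begin{equation}
\label{eq:N}
N_\ell=r!\,\prod_{a=1}^r|\Sp_{2h_a}(\bF_\ell)|,
\qquad
|\Sp_{2h}(\bF_\ell)|=\ell^{h^2}\prod_{i=1}^h(\ell^{2i}-1).
\end{equation}

\begin{prop}
\label{prop:sum}
Let $Z\subset\cM_{g,1}$ be a subvariety of dimension $k\ge2g$. Then
$\int_{\Zbar}\psi^k$ is a finite sum of rational numbers, each with the
following property. There is a type $(h_1,\dots,h_r)$ with $r\ge k-2g+2$ such
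that the number lies in $N_\ell^{-1}\bZ$ for every prime $\ell\ge3$.
\end{prop}

\begin{proof}
The image of $\bE\to\bL$ on $\Zbar$ is $\mathcal I\cdot\bL$ for a nonzero ideal
sheaf $\mathcal I$. Let $\widetilde Z$ be the blow-up of $\mathcal I$ and $F$ its
exceptional Cartier divisor. On $\widetilde Z$ there is an exact sequence of
vector bundles
$$
0\longrightarrow K\longrightarrow\bE\longrightarrow\bL(-F)\longrightarrow0 .
$$
Put $\nu=\psi-F$. Mumford's relation $c(\bE)c(\bE^*)=1$ \cite{Mum} gives
$c(K)c(K^*)=(1-\nu^2)^{-1}$ with rational coefficients. Since $K$ has rank
$g-1$, we conclude that $\nu^{2g}=0$. Write $[F]=\sum_Ve_V[V]$, where the $V$
are the components of $F$ and the $e_V$ are integers. Then
\begin{equation}
\label{eq:telescope}
\int_{\Zbar}\psi^k=\int_{\widetilde Z}(\psi^k-\nu^k)
=\sum_Ve_V\sum_{m=k-2g}^{k-1}\int_V\psi^m\nu^{k-1-m}.
\end{equation}

Fix $V$. By Lemma~\ref{lem:star}, a dense open substack $V^\circ$ maps to the
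locus $\mathcal S$ of stars of some type. Since $V\to\Mbar_{g,1}$ is projective,
its fiber product with \eqref{eq:glue} is a projective scheme. Let $Y$ be the
closure in it of the preimage of $V^\circ$. The cycle $[Y]$ pushes forward to
$N[V]$ with $N$ dividing $N_\ell$, so
$$
N\int_V\psi^m\nu^{k-1-m}=\int_Y\psi^m\nu^{k-1-m}.
$$
The right-hand side is an intersection number of line bundles on a projective
scheme, hence an integer. On $Y$ the class $\psi$ is pulled back from
$\Mbar_{0,r+1}$, which has dimension $r-2$. So the integral vanishes unless
$r-2\ge m\ge k-2g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:psi}(2)]
For each prime $p$ we choose $\ell$ so that the valuation $v_p(N_\ell)$ is
small. If $p$ is odd, Dirichlet's theorem provides a prime $\ell\ge3$ that is a
primitive root modulo $p^2$. Then
\begin{equation}
\label{eq:Minkowski}
v_p\big(|\Sp_{2h}(\bF_\ell)|\big)
=\sum_{s\ge0}\left\lfloor\frac{2h}{p^s(p-1)}\right\rfloor
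\le\frac{2hp}{(p-1)^2},
\end{equation}
and the valuation is $0$ unless $2h\ge p-1$.

Let $p\ge5$ and put $w_p=p/((p-1)(p-3))$. The condition $2h\ge p-1$ is
equivalent to $2h/(p-1)\le(2h-2)/(p-3)$. Thus the valuation in
\eqref{eq:Minkowski} is at most $(2h-2)w_p$ for every $h\ge1$. We also have
$v_p(r!)\le r/(p-1)\le rw_p$. For the types that occur in
Proposition~\ref{prop:sum} it follows that
$$
v_p(N_\ell)\le\Big(r+\sum_{a=1}^r(2h_a-2)\Big)w_p=(2g-r)w_p\le(4g-2-k)w_p .
$$
If $p>2g+1$, then $v_p(N_\ell)=0$. For $p=3$, \eqref{eq:Minkowski} gives
$v_3(N_\ell)\le2g$. For $p=2$ we take $\ell=3$; since $v_2(9^i-1)=3+v_2(i)$, we
get $v_2(N_3)\le5g$.

The logarithm of the denominator of $\int_{\Zbar}\psi^k$ is therefore at most
$$
Cg+(4g-2-k)\sum_{5\le p\le2g+1}w_p\log p .
$$
Since $w_p=1/p+O(1/p^2)$, Mertens' theorem shows that the sum is
$\log g+O(1)$.
\end{proof}

\section{From the volume to the Euler characteristic}
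\label{sect:euler}

In this section we work with closed surfaces and prove the following estimate.

\begin{prop}
\label{prop:euler}
Let $P$ be a perverse sheaf on $\cM_g$, and $Z$ an irreducible component of its
support, of dimension $k$. Then
$$
\chi(P)\ge(6g-6)^{-k}\int_{\Zbar}\kappa_1^k .
$$
\end{prop}

We start with the corresponding pointwise inequality.

\begin{lem}
\label{lem:chern}
Let $V$ be a complex submanifold of dimension $k$ of Teichm\"uller space, with
the induced Weil--Petersson metric. The top Chern form of its cotangent bundle
satisfies $c_k(T^*V)\ge(6g-6)^{-k}\hk^k$.
\end{lem}

\begin{proof}
Let $\mu_1,\dots,\mu_k$ be an orthonormal basis of the tangent space of $V$ at a
surface $S$. Let $G=2(2-\Delta)^{-1}$, and let $G(z,w)>0$ be its kernel. By
Tromba \cite{Tr} and Wolpert \cite{W86}, the curvature of the cotangent bundle
of Teichm\"uller space is
$$
R_{a\bar bc\bar d}
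=\int_SG(\mu_a\bar\mu_b)\,\mu_c\bar\mu_d\,dA
+\int_SG(\mu_a\bar\mu_d)\,\mu_c\bar\mu_b\,dA .
$$
We regard a tensor of this kind as the Hermitian form
$R(A)=\sum R_{a\bar bc\bar d}A_{ac}\bar A_{bd}$ on symmetric matrices $A$. By the
Gauss equation, the curvature $R^V$ of $T^*V$ satisfies $R^V\ge R$.

For a harmonic Beltrami differential, $\Delta\log|\mu|^2=-4$ away from the
zeros. So $(2-\Delta)|\mu|^2\le6|\mu|^2$, which gives Wolf's inequality
$G(|\mu|^2)\ge\frac13|\mu|^2$ \cite{Wf}. Apply it to
$H(z,w)=\sum A_{ac}\mu_a(z)\mu_c(w)$ for fixed $w$. We obtain
$$
R(A)=2\iint G(z,w)\,|H(z,w)|^2\,dA(z)\,dA(w)
\ge\frac23\int_S|H(w,w)|^2\,dA(w).
$$
Thus $R^V\ge\frac23R^0$, where
$R^0_{a\bar bc\bar d}=\int_S\mu_a\bar\mu_b\mu_c\bar\mu_d\,dA$.

Expanding the determinant of the curvature matrix gives
$c_k(T^*V)=\pi^{-k}\Phi(R^V)\,\omega^k/k!$, where
$$
\Phi(R)=\sum_{\sigma,\tau,\upsilon\in\mathfrak S_k}\sgn(\sigma\tau\upsilon)
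\prod_{a=1}^kR_{a\,\overline{\sigma(a)}\,\tau(a)\,\overline{\upsilon(a)}} .
$$
If $R\ge0$, Wick's formula identifies $\Phi(R)$ with the expectation of
$|\det B|^2$, where $B$ is a centered complex Gaussian symmetric matrix such
that $B_{ac}\bar B_{bd}$ has expectation $R_{a\bar bc\bar d}$. The function
$|\det|^2$ is plurisubharmonic, so adding an independent centered complex
Gaussian matrix to $B$ does not decrease this expectation. Hence $\Phi$ is
monotone, and $\Phi(R^V)\ge(2/3)^k\Phi(R^0)$.

Let $J(z_1,\dots,z_k)=\det(\mu_b(z_a))$, so that $\int_{S^k}|J|^2=k!$.
Antisymmetrization and the Cauchy--Schwarz inequality give
$$
\Phi(R^0)=\int_{S^k}\prod_a\mu_a(z_a)\,\bar J\,|J|^2
=\frac1{k!}\int_{S^k}|J|^4\ge\frac{k!}{(4\pi(g-1))^k}.
$$
The lemma follows, since $\omega=\pi^2\hk$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:euler}]
Take Looijenga's smooth projective cover of $\Mbar_g$ \cite{Lo}, and blow up
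boundary strata if necessary. This gives a pair $(X,D)$ with simple normal
crossings such that $U=X\setminus D$ is finite and \'etale over $\cM_g$, and
$\Omega=\Omega^1_X(\log D)$ is the pullback of the logarithmic cotangent bundle
of $\Mbar_g$.

Write the characteristic cycle of $P|_U$ as $\sum_Vm_V[T_V^*U]$. Since $P$ is
perverse, all $m_V$ are non-negative, and $m_V\ge1$ for each component $V$ of
$Z_U$ \cite{KS}. The logarithmic index theorem of Wu and Zhou \cite{WZ} (see
also \cite[Theorem~1.1]{MRWW}) states that
\begin{equation}
\label{eq:index}
\chi(U,P|_U)=\sum_Vm_V\,\big[\,\overline{T_V^*U}\,\big]\cdot[X],
\end{equation}
where the closures are taken in the total space of $\Omega$, and $X$ is the zero
section.

Fix $V$, of dimension $d$. Choose a resolution $Y$ of its closure in $X$ on
which the cotangent bundle of $V_{\rm reg}$ extends to a quotient bundle
$\mathcal Q$ of $\Omega|_Y$. The kernel of $\Omega|_Y\to\mathcal Q$ maps
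properly and birationally onto $\overline{T_V^*U}$. So the intersection number
in \eqref{eq:index} is $\int_Yc_d(\mathcal Q)$.

Over $U$, the quotient Weil--Petersson metric on $\mathcal Q$ is Griffiths
semipositive. It induces a semipositive metric on $\cO(1)$ over the bundle
$\bP(\mathcal Q)$ of quotient lines, and by (c) this metric satisfies the growth
condition of Lemma~\ref{lem:mass}. The Segre forms of $\mathcal Q$ are, up to
sign, the fiber integrals of the powers of $c_1(\cO(1))$ \cite{Mou,Div}.
Applying Lemma~\ref{lem:mass} to the fiber powers of $\bP(\mathcal Q)$ over $Y$,
we see that every monomial of degree $d$ in the Segre forms is integrable, and
that its integral is the corresponding Segre number. The top Chern form is a
polynomial in the Segre forms. Therefore
$$
\int_Yc_d(\mathcal Q)=\int_{V_{\rm reg}}c_d(T^*V_{\rm reg})
\ge(6g-6)^{-d}\int_{V_{\rm reg}}\hk^d\ge0
$$
by Lemma~\ref{lem:chern}. In \eqref{eq:index} we keep only the components of
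$Z_U$, and divide by the degree of $U\to\cM_g$.
\end{proof}

\section{Consequences of the inequalities}
\label{sect:consequences}

We now combine the estimates of the last three sections.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\pi:\Mbar_{g,1}\to\Mbar_g$ be the universal curve. Then $Z_1=\pi^{-1}(Z)$
is a subvariety of $\cM_{g,1}$ of dimension $k+1=3g-2-j\ge2g$, with closure
$\pi^{-1}(\Zbar)$. By Theorem~\ref{thm:psi}, the integral of $\psi^{k+1}$ over
$\Zbar_1$ is a positive rational number with denominator at most $C^gg^{g+j}$.
Hence it is at least $c^gg^{-g-j}$, and \eqref{eq:upper} gives
\begin{equation}
\label{eq:pointed}
\int_{\Zbar_1}\kappa_1^{k+1}\ge c^g\,\big((k+1)!\big)^2\,g^{-g-j}.
\end{equation}

To remove the marked point, put
$s_i=\int_{\Zbar_1}\psi^i(\pi^*\kappa_1)^{k+1-i}$. Then $s_0=0$, and $s_i>0$ for
$1\le i\le k+1$. Since $\pi_*\psi=2g-2$ and $\pi_*\psi^2=\kappa_1$, we have
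$$
s_1=(2g-2)\int_{\Zbar}\kappa_1^k,\qquad s_2=\int_{\Zbar}\kappa_1^k .
$$
The classes $\psi$ and $\pi^*\kappa_1$ are nef, so the sequence $s_i$ is
log-concave by the Khovanskii--Teissier inequalities \cite[Section~1.6]{Laz}. As
$s_2\le s_1$, we get $s_i\le s_1$ for all $i$. On $\Mbar_{g,1}$ we have
$\kappa_1=\pi^*\kappa_1+\psi$, and so
$$
\int_{\Zbar_1}\kappa_1^{k+1}\le2^{k+1}(2g-2)\int_{\Zbar}\kappa_1^k .
$$
Since $g\le k\le3g$, we have $k!\ge(g/3)^k$. From \eqref{eq:pointed} we conclude
that
$$
\frac1{k!}\int_{\Zbar}\kappa_1^k\ge c^g\,k!\,g^{-g-j}\ge c^g\,g^{2(g-j)}.
$$

We also have $k!/(6g-6)^k\ge18^{-k}$. Thus Proposition~\ref{prop:euler} gives
the same bound for $\chi(P)$, with a smaller $c$. When $P$ is the intersection
complex of $Z$, we have $\chi(P)=(-1)^kI\chi(Z)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rational}]
Let $Z$ be the closure of the image of $f$. Resolve $f$ as a map to the coarse
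space of $\Mbar_g$. On the resolution, $f^*\kappa_1$ and the hyperplane class
$H$ are nef. The Khovanskii--Teissier inequalities and Theorem~\ref{thm:main}
give
$$
e^k=(f^*\kappa_1\cdot H^{k-1})^k\ge(f^*\kappa_1)^k
\ge\int_{\Zbar}\kappa_1^k\ge k!\,c^g\,g^{2(k-2g)}.
$$
Taking $k$-th roots gives $e\ge c\,g^{3-4g/k}$. If $e=O(g)$, then
$(k-2g)\log g\le O(g)$.
\end{proof}

\appendix
\section{Examples}

For the whole moduli space we have
$\int_{\Mbar_{g,1}}\psi^{3g-2}=1/(24^g\,g!)$ by the Witten--Kontsevich theorem
\cite{K}, and the volume is $g^{2g}e^{O(g)}$. So both parts of
Theorem~\ref{thm:psi}, and Theorem~\ref{thm:main} for $j=0$, are sharp up to a
factor $C^g$.

In genus $0$ with $n=k+3$ we have
$\int\psi_1^{d_1}\cdots\psi_n^{d_n}=k!/(d_1!\cdots d_n!)$. For every choice of
the $d_i$, inequality \eqref{eq:upper} then reads
$\int\kappa_1^k\ge c^k(k!)^2$. This is the true order of growth \cite{KMZ}.

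The hyperelliptic locus $\mathcal H_g$ is smooth of codimension $g-2$, and
$$
\chi(\mathcal H_g)=\frac{\chi(\cM_{0,2g+2})}{2\,(2g+2)!}
=-\frac1{4g(2g+1)(2g+2)}.
$$
By Proposition~\ref{prop:euler} its volume is at most $C^g$. So
Theorem~\ref{thm:main} is sharp up to a factor $C^g$ for $j=g-2$ as well.

For $2\le N\le(g+2)/2$, the locus of curves of gonality at most $N$ has
dimension $2g+2N-5$, and the bound is $c^gg^{4N-4}$. For every irreducible
divisor in $\cM_g$, such as a Brill--Noether divisor or the theta-null divisor,
the bound is $c^gg^{2g}$.

\begin{thebibliography}{99}

\bibitem{AM} M.~Akdenizli and S.~Memariansorkhabi, \emph{Euler characteristics
of perverse sheaves on complex ball quotients}, arXiv:2611.31124.

\bibitem{AMP} D.~Arapura, C.~Mese and D.~Patel, \emph{A higher dimensional log
Riemann--Hurwitz inequality and rigidity of covers}, arXiv:2609.13081.

\bibitem{AP} D.~Arapura and D.~Patel, \emph{Nonnegativity of signed Euler
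characteristics of moduli of curves and abelian varieties}, Math. Ann.
\textbf{394} (2026), Article 34.

\bibitem{AC} E.~Arbarello and M.~Cornalba, \emph{Combinatorial and
algebro-geometric cohomology classes on the moduli spaces of curves},
J. Algebraic Geom. \textbf{5} (1996).

\bibitem{Bers} L.~Bers, \emph{Spaces of degenerating Riemann surfaces},
Ann. of Math. Studies \textbf{79} (1974).

\bibitem{D} P.~Deligne, \emph{Le lemme de Gabber}, Ast\'erisque \textbf{127}
(1985).

\bibitem{Div} S.~Diverio, \emph{Segre forms and Kobayashi--L\"ubke inequality},
arXiv:1503.02512.

\bibitem{EG} T.~Ekedahl and G.~van der Geer, \emph{The order of the top Chern
class of the Hodge bundle on the moduli space of abelian varieties}, Acta Math.
\textbf{192} (2004).

\bibitem{EMM} A.~Eskin, G.~Margulis and S.~Mozes, \emph{Upper bounds and
asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of
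Math. \textbf{147} (1998).

\bibitem{GV} T.~Graber and R.~Vakil, \emph{Relative virtual localization and
vanishing of tautological classes on moduli spaces of curves}, Duke Math. J.
\textbf{130} (2005).

\bibitem{Gr} S.~Grushevsky, \emph{An explicit upper bound for Weil--Petersson
volumes of the moduli spaces of punctured Riemann surfaces}, Math. Ann.
\textbf{321} (2001).

\bibitem{HZ} J.~Harer and D.~Zagier, \emph{The Euler characteristic of the
moduli space of curves}, Invent. Math. \textbf{85} (1986).

\bibitem{Ho} D.~Holmes, \emph{Denominators of Hodge integrals and Minkowski
numbers}, arXiv:2610.30274.

\bibitem{HT} J.-M.~Hwang and W.-K.~To, \emph{Volumes of complex analytic
subvarieties of Hermitian symmetric spaces}, Amer. J. Math. \textbf{124} (2002).

\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds},
Springer, 1990.

\bibitem{KMZ} R.~Kaufmann, Yu.~Manin and D.~Zagier, \emph{Higher
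Weil--Petersson volumes of moduli spaces of stable $n$-pointed curves}, Comm.
Math. Phys. \textbf{181} (1996).

\bibitem{K} M.~Kontsevich, \emph{Intersection theory on the moduli space of
curves and the matrix Airy function}, Comm. Math. Phys. \textbf{147} (1992).

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I},
Springer, 2004.

\bibitem{LX} K.~Liu and H.~Xu, \emph{Intersection numbers and automorphisms of
stable curves}, arXiv:math/0608209.

\bibitem{LP} X.~Liu and R.~Pandharipande, \emph{New topological recursion
relations}, J. Algebraic Geom. \textbf{20} (2011).

\bibitem{Lo} E.~Looijenga, \emph{Smooth Deligne--Mumford compactifications by
means of Prym level structures}, J. Algebraic Geom. \textbf{3} (1994).

\bibitem{Ma} H.~Masur, \emph{The extension of the Weil--Petersson metric to the
boundary of Teichm\"uller space}, Duke Math. J. \textbf{43} (1976).

\bibitem{MRWW} L.~Maxim, J.~Rodriguez, B.~Wang and L.~Wu, \emph{Logarithmic
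cotangent bundles, Chern--Mather classes, and the Huh--Sturmfels involution
conjecture}, arXiv:2202.00554.

\bibitem{Mir} M.~Mirzakhani, \emph{Growth of Weil--Petersson volumes and random
hyperbolic surfaces of large genus}, J. Differential Geom. \textbf{94} (2013).

\bibitem{MZ} M.~Mirzakhani and P.~Zograf, \emph{Towards large genus asymptotics
of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal.
\textbf{25} (2015).

\bibitem{Mou} C.~Mourougane, \emph{Computations of Bott--Chern classes on
$\bP(E)$}, Duke Math. J. \textbf{124} (2004).

\bibitem{MP} M.~Mulase and M.~Penkava, \emph{Topological recursion for the
Poincar\'e polynomial of the combinatorial moduli space of curves},
arXiv:1009.2135.

\bibitem{Mum} D.~Mumford, \emph{Towards an enumerative geometry of the moduli
space of curves}, Arithmetic and Geometry II, Birkh\"auser, 1983.

\bibitem{ST} G.~Schumacher and S.~Trapani, \emph{Estimates of Weil--Petersson
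volumes via effective divisors}, Comm. Math. Phys. \textbf{222} (2001).

\bibitem{TZ} L.~Takhtajan and P.~Zograf, \emph{A local index theorem for
families of $\bar\partial$-operators on punctured Riemann surfaces and a new
K\"ahler metric on their moduli spaces}, Comm. Math. Phys. \textbf{137} (1991).

\bibitem{Tr} A.~Tromba, \emph{On a natural algebraic affine connection on the
space of almost complex structures and the curvature of Teichm\"uller space with
respect to its Weil--Petersson metric}, Manuscripta Math. \textbf{56} (1986).

\bibitem{Wf} M.~Wolf, \emph{The Weil--Petersson Hessian of length on
Teichm\"uller space}, J. Differential Geom. \textbf{91} (2012).

\bibitem{W85} S.~Wolpert, \emph{On obtaining a positive line bundle from the
Weil--Petersson class}, Amer. J. Math. \textbf{107} (1985).

\bibitem{W86} S.~Wolpert, \emph{Chern forms and the Riemann tensor for the
moduli space of curves}, Invent. Math. \textbf{85} (1986).

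\bibitem{W90} S.~Wolpert, \emph{The hyperbolic metric and the geometry of the
universal curve}, J. Differential Geom. \textbf{31} (1990).

\bibitem{W07} S.~Wolpert, \emph{Cusps and the family hyperbolic metric}, Duke
Math. J. \textbf{138} (2007).

\bibitem{WZ} L.~Wu and P.~Zhou, \emph{Log $\mathcal D$-modules and index
theorems}, Forum Math. Sigma \textbf{9} (2021).

\end{thebibliography}

\end{document}
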